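\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\m}{\mathfrak m}
\newcommand{\pv}{\mathrm{PV}\!}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Stable operators in Lipschitz domains]{Boundary Harnack and Dahlberg theorems\\ for general stable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $Lu=f$ in Lipschitz domains, where $L$ generates an arbitrary nondegenerate symmetric stable process of order $2s$. The spectral measure may be singular, so that no Harnack inequality is available.

We first prove that the boundary Harnack principle holds above all Lipschitz graphs of constant $M$ if and only if the spectral measure charges the cone $\{|\theta_n|>M|\theta'|\}$.

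Next we show that, for every $L$ and every Lipschitz domain, $u/d^s$ has a finite nontangential limit at almost every boundary point, $d$ being the distance to the boundary. For $s>\frac14$ we prove that Hopf's lemma holds almost everywhere and that, under the cone condition, the trace of $u/d^s$ satisfies Dahlberg's reverse H\"older inequality with an exponent $p>2$.

The threshold $\frac14$ is exact. For each $s\le\frac14$, Hopf's lemma can fail on a set of positive measure in the boundary of a $C^1$ domain.
\end{abstract}

\maketitle

\section{Introduction and results}

Two theorems govern the behavior of a positive harmonic function that vanishes on part of a Lipschitz boundary. By the boundary Harnack principle, any two such functions have a H\"older continuous quotient. By Dahlberg's theorem \cite{D}, the normal derivative is finite and positive almost everywhere, and it satisfies a reverse H\"older inequality with an exponent larger than $2$.

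In this paper we determine what becomes of these theorems when Brownian motion is replaced by an arbitrary symmetric stable process in $\R^n$, $n\ge2$. The generator is then
\begin{equation}\label{L}
Lu(x)=\int_{S^{n-1}}\int_{\R}\bigl(u(x+r\theta)+u(x-r\theta)-2u(x)\bigr)\frac{dr}{|r|^{1+2s}}\,d\mu(\theta),
\end{equation}
where $s\in(0,1)$ and the spectral measure $\mu$ is nonnegative and, without loss of generality, even. Writing $A(\xi)=\int|\xi\cdot\theta|^{2s}d\mu(\theta)$, we take ellipticity to mean
\begin{equation}\label{ell}
A(\xi)\ge\lambda|\xi|^{2s},\qquad \mu(S^{n-1})\le\Lambda,\qquad 0<\lambda\le\Lambda<\infty .
\end{equation}
The class contains the fractional Laplacian, but also
\begin{equation}\label{cyl}
-L=(-\partial_{11})^s+\dots+(-\partial_{nn})^s ,
\end{equation}
for which the Harnack inequality is false; see \cite{BC,BS}.

In regular domains the theory is well understood. Ros-Oton and Serra \cite{RS} proved sharp interior estimates for all operators \eqref{L}--\eqref{ell}. They also showed that the solution of
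\begin{equation}\label{dir}
Lu=f\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^n\setminus\Omega,
\end{equation}
satisfies $u/d^s\in C^{s-\epsilon}(\overline\Omega)$ when $f$ is bounded and $\Omega$ is a bounded $C^{1,1}$ domain. Here $d=\operatorname{dist}(\cdot,\partial\Omega)$, and the trace of $u/d^s$ plays the role of the normal derivative. See \cite{RS2} for $C^{1,\alpha}$ domains, \cite{GR} for optimal $C^s$ regularity without homogeneity of the kernel, and the book \cite{FR}.

In Lipschitz domains much more has been required of the operator. The boundary Harnack principle for the fractional Laplacian is due to Bogdan \cite{B}, and it was extended to general open sets in \cite{SW,BKK}. The versions in \cite{BKuK,RS3} cover many other operators, but among the stable ones they need
\begin{equation}\label{comp}
d\mu=a(\theta)\,d\theta,\qquad 0<c\le a\le C .
\end{equation}
For the obstacle problem, where this principle is a standard tool, densities in $L^p$ were treated in \cite{RW}. Recently, Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR} established a Dahlberg theorem and $L^2$-solvability for the fractional Laplacian. They extended their results to the class \eqref{comp}, where the boundary Harnack and Green function estimates that they use are available.

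Our goal is to remove \eqref{comp} altogether. Two obstructions then appear, one in the geometry of the domain and one in the order of the operator, and we locate both exactly.

Fix $M>0$, let $Q_r=\{|x'|<r,\ |x_n|<(M+1)r\}$, and consider
\begin{equation}\label{epi}
\Omega=\{x_n>g(x')\},\qquad |\nabla g|\le M .
\end{equation}
The geometric condition is that the process can jump into the cone $\mathcal C_M=\{x_n>M|x'|\}$:
\begin{equation}\label{cone}
\int_{S^{n-1}}\bigl(|\theta_n|-M|\theta'|\bigr)_+\,d\mu(\theta)\ge\kappa>0 .
\end{equation}

\begin{thm}\label{thm-bhp}
Let $s\in(0,1)$, let $L$ satisfy \eqref{L}, \eqref{ell} and \eqref{cone}, and let $\Omega$ be as in \eqref{epi} with $g(0)=0$. Let $u,v\in L^\infty(\R^n)\cap C(Q_1)$ vanish in $Q_1\setminus\Omega$ and satisfy
\[Lu=f\quad\text{and}\quad -1\le Lv\le0\qquad\text{in }\Omega\cap Q_1 .\]
Assume that $0\le v\le1$ in $\R^n$ and $v(e_n/2)\ge\delta_0>0$. Then
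\[\|u/v\|_{C^\alpha(\Omega\cap Q_{1/2})}\le C\bigl(\|u\|_{L^\infty(\R^n)}+\|f\|_{L^\infty(\Omega\cap Q_1)}\bigr).\]
The exponent $\alpha>0$ depends only on $n,s,\lambda,\Lambda,M,\kappa$, and $C$ depends also on $\delta_0$.
\end{thm}

One pair of atoms is enough for \eqref{cone}. The condition holds for every $L$ if $M\le M_0:=\frac12(\lambda/\Lambda)^{1/s}$, since $\int|\theta_n|d\mu\ge\int\theta_n^2d\mu\ge2M_0\Lambda$. It is also necessary: when $\mu(\mathcal C_M)=0$, the cone $\mathcal C_M$ carries two nonnegative $L$-harmonic functions with unbounded quotient (Proposition \ref{ex-cone}). In particular, $L$ satisfies the boundary Harnack principle in all Lipschitz domains if and only if $\operatorname{supp}\mu=S^{n-1}$.

The second result has no condition relating the operator to the domain.

\begin{thm}\label{thm-ae}
Let $L$ be any operator of the form \eqref{L}--\eqref{ell} and $\Omega$ any bounded Lipschitz domain. Let $f\in L^\infty(\Omega)$, and let $u$ solve \eqref{dir}.
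\begin{itemize}
\item[(a)] For every $s\in(0,1)$, the quotient $u/d^s$ has a finite nontangential limit at $\mathcal H^{n-1}$-almost every point of $\partial\Omega$.
\item[(b)] If $s>\frac14$, $f\le0$ and $f\not\equiv0$, then this limit is positive almost everywhere.
\end{itemize}
\end{thm}

Part (b) is false for every $s\le\frac14$, already for the operator \eqref{cyl} in a $C^1$ domain (Proposition \ref{ex-quarter}). It comes from the following quantitative statement, which is Dahlberg's theorem for general stable operators.

\begin{thm}\label{thm-dahl}
In the setting of Theorem \ref{thm-bhp}, assume $s>\frac14$. Then $v/d^s$ has a nontangential limit $k_v$ almost everywhere on $\partial\Omega\cap Q_{1/2}$. There is $p>2$ such that
\[\Bigl(\fint_{\partial\Omega\cap B_r(z)}k_v^p\Bigr)^{1/p}\le C\,\frac{v(z+re_n)}{r^s}\le C^2\fint_{\partial\Omega\cap B_r(z)}k_v\]
for all $z\in\partial\Omega\cap Q_{1/4}$ and $r\le\frac18$. Moreover,
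\[\Bigl\|\sup_{0<r<1/8}r^{-s}|u(\cdot+re_n)|\Bigr\|_{L^p(\partial\Omega\cap Q_{1/4})}\le C\bigl(\|u\|_{L^\infty(\R^n)}+\|f\|_{L^\infty(\Omega\cap Q_1)}\bigr).\]
The constants $p$ and $C$ have the same dependence as $\alpha$ and $C$ in Theorem \ref{thm-bhp}.
\end{thm}

What is new in these theorems is that they hold without \eqref{comp}, and that their hypotheses are sharp. For operators satisfying \eqref{comp}, and for the solvability of the Dirichlet problem with rough data, which we do not discuss, we refer to \cite{CFR}.

Let us describe the proofs. We compare all solutions with one global solution $V$ that is monotone in the directions of $\mathcal C_M$. Monotonicity replaces the Harnack inequality for $V$, and \eqref{cone} forces $V$ to grow more slowly than $r^{2s}$. From there, Theorem \ref{thm-bhp} follows by comparisons with the torsion function, as in \cite{BKK,RS3}.

Following Jerison and Kenig \cite{JK}, and as in \cite{CFR}, we then use an identity of Rellich--Pohozaev type. It produces a measure on $\partial\Omega$ whose density is comparable to $(V/d^s)^2$, but it does not prevent this measure from having a singular part. We exclude that by bounding $\int\log(V/d^s)$ from below. The argument is related in spirit to the Carleson measure estimates of \cite{KP,DLM} for second order equations. The new difficulty is caused by long jumps almost tangent to the boundary. Heuristically, if $\mu$ has a tangential atom, a step of height $\epsilon$ in the boundary changes $V/d^s$ at distance $X$ by about $(\epsilon/X)^{2s}$. This is square integrable at infinity exactly when $s>\frac14$.

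Section \ref{s2} collects some comparison lemmas, and Section \ref{s3} contains the proof of Theorem \ref{thm-bhp}. The Rellich identity is the subject of Section \ref{s4} and the logarithmic estimate that of Section \ref{s5}. Theorems \ref{thm-ae} and \ref{thm-dahl} are deduced in Section \ref{s6}. The two counterexamples are in Section \ref{s7}.

\section{Comparison lemmas}\label{s2}

We write $Lu(x)=\pv\int(u(x+y)-u(x))K(dy)$, where $K$ is the image of $2|r|^{-1-2s}dr\,d\mu(\theta)$ under $y=r\theta$. Functions are Borel and grow at most like $|x|^\beta$ for some $\beta<2s$. Equations and inequalities are meant in the sense of distributions. Unless we say otherwise, constants depend only on $n,s,\lambda,\Lambda,M,\kappa$, and $\asymp$ means comparability with such constants. We set $Q_r(z)=z+Q_r$.

The following facts are known. For (F1)--(F3) see \cite[Chapters 1 and 2]{FR}, and for (F4)--(F5) see \cite{RS}.
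\begin{itemize}
\item[(F1)] If $D$ is bounded and open, $w$ is continuous near $\overline D$, $Lw\le0$ in $D$, and $w\ge0$ outside $D$, then $w\ge0$.
\item[(F2)] In a bounded Lipschitz domain $D$, problem \eqref{dir} with $f\in L^\infty$ has a unique solution, and it is continuous in $\R^n$. We denote by $T_D$ the solution with $f=-1$.
\item[(F3)] In dimension one, $(-\Delta)^s$ annihilates $t_+^s$ and $t_+^{s-1}$ in $\{t>0\}$. It maps $(\rho^2-t^2)_+^s$ to a positive constant, independent of $\rho$, in $\{|t|<\rho\}$. Hence $T_{B_\rho}\asymp(\rho^2-|x|^2)_+^s$.
\item[(F4)] If $|Lw|\le1$ in $B_1$ and $|w|\le(1+|x|)^\beta$, then $\|w\|_{C^a(B_{1/2})}\le C(a,\beta)$ for all $a<2s$. If $Lw=0$ in $B_1$ and $[w]_{C^s(\R^n)}<\infty$, then $w\in C^{2s+\epsilon}(B_{1/2})$ for some $\epsilon>0$.
\item[(F5)] A continuous solution of $Lw=0$ in $\{x\cdot N>0\}$ that vanishes elsewhere and grows at most like $|x|^\beta$ is a multiple of $(x\cdot N)_+^s$.
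\end{itemize}
We also note that, by \eqref{ell},
\begin{equation}\label{nondeg}
\mu\{|\theta\cdot\nu|\ge c\}\ge c\qquad\text{for all }\nu\in S^{n-1}.
\end{equation}

\begin{lem}\label{lem-comp}
{\rm(a)} Let $D$ be a bounded Lipschitz domain and $S$ a set at positive distance from $D$. Let $w\ge0$ be continuous near $\overline D$. If $Lw\le\epsilon$ and $\int(w1_S)(x+y)K(dy)\ge a+\epsilon$ in $D$, then $w\ge aT_D$.

{\rm(b)} Let $\Omega$ be as in \eqref{epi}, with $g(0)=0$. Let $w\in C(Q_1)$ vanish in $Q_1\setminus\Omega$, with $Lw\ge-1$ in $\Omega\cap Q_1$ and $|w|\le(1+|x|)^\beta$. Then $w\le C(\beta)T_{\Omega\cap Q_1}$ in $Q_{1/2}$.

{\rm(c)} If $w\ge0$ is continuous, $a\ge0$, and $Lw\ge-a$ in $\{w>0\}$, then $Lw\ge-a$ in $\R^n$.
\end{lem}

\begin{proof}
(a) We have $L(w1_{\R^n\setminus S})\le-a$ in $D$, so (F1) applies.

(b) Take $\zeta\in C_c^\infty(Q_{3/4})$ with $0\le\zeta\le1$ and $\zeta=1$ in $Q_{1/2}$. For $C$ large, $\tilde w=w1_{Q_1}-C(1-\zeta)$ is nonpositive outside $\Omega\cap Q_{3/4}$, and $L\tilde w\ge-C'$ in that set. Thus $\tilde w\le C'T_{\Omega\cap Q_1}$.

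(c) Let $w^\delta$ be a mollification of $w$. Let $H$ be smooth and convex, vanishing near $0$, with $0\le H'\le1$. On any compact set, $LH(w^\delta)\ge H'(w^\delta)Lw^\delta\ge-a$ for small $\delta$. Let $\delta\to0$, and then let $H$ tend to the identity on $[0,\infty)$.
\end{proof}

In (b), $T_{\Omega\cap Q_1}$ lies below the torsion function of a fixed ball from which the cone $-\overline{\mathcal C_M}$ has been removed. It therefore tends to zero at the origin with a modulus independent of $g$. Together with (F4), this shows that solutions vanishing outside domains \eqref{epi}, with uniform bounds on the growth and on the right-hand side, are locally equicontinuous. We use this compactness without further comment.

\begin{lem}\label{lem-chain}
Given $\rho,l>0$, there is $c=c(\rho,l)>0$ with the following property. Let $w\ge0$ be continuous and satisfy $Lw\le c$ in the $2\rho$-neighborhood of a curve of length at most $l$ joining $p$ to $p'$. If $w\ge1$ in $B_\rho(p)$, then $w\ge c$ in $B_\rho(p')$.
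\end{lem}

\begin{proof}
By scaling and a finite iteration, it is enough to pass from $w\ge1$ in $B_1$ to $w\ge c$ in $B_{1+\delta}$, for some fixed $\delta>0$. Let $|\nu|=1$ and $x\in B_{2\delta}(\nu)$. If $\delta$ is small, each line through $x$ with direction in the set \eqref{nondeg} meets $B_{1-3\delta}$ in a segment of length at least $c$. Apply Lemma \ref{lem-comp}(a) with $D=B_{2\delta}(\nu)$ and $S=B_{1-3\delta}$.
\end{proof}

\section{The boundary Harnack principle}\label{s3}

In Sections \ref{s3}--\ref{s5} we assume \eqref{epi} and \eqref{cone}. The set $\Sigma=\{\theta_n-M|\theta'|\ge c_1\}$ then satisfies $\mu(\Sigma)\ge c_1$ for some $c_1\in(0,1)$.

Local questions reduce to periodic graphs. Indeed, if $g(0)=0$, truncate $g$ between $\pm M(2-|x'|)_+$ and extend the result from $[-2,2]^{n-1}$ with period $4$. The new function is $M$-Lipschitz and equals $g$ for $|x'|\le1$. We call it the \emph{periodization} of $g$.

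\subsection{A monotone solution}

\begin{lem}\label{lem-V}
Let $g$ be bounded. There is a unique continuous function $V$ with $LV=0$ in $\Omega$ and $V=0$ outside $\Omega$, such that $V-(x_n)_+^s$ is bounded and tends to $0$ uniformly as $x_n\to\infty$. It is positive in $\Omega$. If $\tilde V$ corresponds to $\tilde\Omega$ and $\Omega+y\subset\tilde\Omega$, then $V\le\tilde V(\cdot+y)$.
\end{lem}

\begin{proof}
Let $U(x_n)\ge0$ be smooth, vanish for $x_n\le\|g\|_\infty$, and equal $x_n^s$ for large $x_n$. Since $LU$ is bounded, (F2) gives $V_R$ with $LV_R=0$ in $\Omega\cap Q_R$ and $V_R=U$ elsewhere. By comparison, $(x_n-C_g)_+^s\le V_R\le(x_n+C_g)_+^s$. A limit as $R\to\infty$ gives $V$, which is positive in $\Omega$ by Lemma \ref{lem-chain}.

In a strip $\{|x_n|<R\}$, the function $(1+|x|^2)^{s/2}+C(4R^2-x_n^2)_+^s$ is a positive supersolution that tends to infinity. Hence (F1) holds for bounded functions in open subsets of strips. Applying it to $\tilde V(\cdot+y)-V+\epsilon$ in $\Omega\cap\{x_n<R\}$, with $R$ large, gives the last assertion. The same argument gives uniqueness.
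\end{proof}

In particular $(x_n-\sup g)_+^s\le V\le(x_n-\inf g)_+^s$, the function $V$ is periodic when $g$ is, and
\begin{equation}\label{mono}
V(x+y)\ge V(x)\qquad\text{for all }y\in\overline{\mathcal C_M}.
\end{equation}
For $z\in\partial\Omega$ we put $m_z(r)=V(z+re_n)$ and $V^{z,r}(x)=V(z+rx)/m_z(r)$.

\begin{lem}\label{lem-growth}
There is $\beta\in(s,2s)$ such that $m_z(Rr)\le CR^\beta m_z(r)$ for all $r>0$ and $R\ge1$.
\end{lem}

\begin{proof}
Let $D=B_{cr}(z+re_n)\subset z+\mathcal C_M$, with $c$ small. By \eqref{mono}, $V(x+\rho\theta)\ge m_z(c_1\rho)$ for $x\in D$, $\theta\in\Sigma$ and $\rho>0$. Using the jumps with $\rho\ge r/c_1$ in Lemma \ref{lem-comp}(a), we get
\[m_z(r)\ge cr^{2s}I(r),\qquad I(r):=\int_r^\infty m_z(\rho)\rho^{-1-2s}d\rho .\]
That is, $-rI'\ge cI$, so $I(Rr)\le R^{-c}I(r)$. Since $m_z$ is nondecreasing, we also have $m_z(r)\le2s\,r^{2s}I(r)$. The lemma follows.
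\end{proof}

From now on $\beta$ is this exponent. The lemma and \eqref{mono} give
\begin{equation}\label{growth}
V^{z,r}(x)\le C(1+|x|)^\beta .
\end{equation}
They also give $V(x)\asymp m_z(r)$ whenever $x\in\Omega$ and $|x-z|\asymp d(x)\asymp r$. For a periodization, $m_z(1)\asymp1$.

\begin{prop}\label{prop-two}
Let $g$ be bounded, $g(0)=0$, and $W=V/V(e_n)$.
\begin{itemize}
\item[(a)] $W\asymp T_{\Omega\cap Q_1}$ in $Q_{1/2}$.
\item[(b)] If $w$ is as in Lemma \ref{lem-comp}{\rm(b)}, then $w\le CW$ in $Q_{1/2}$.
\item[(c)] There is $R_0$, and for each $\delta>0$ there is $c_\delta>0$, such that the following holds. Let $w\ge0$ be continuous in $Q_{R_0}$, with $Lw\le c_\delta$ in $\Omega\cap Q_{R_0}$. If $w\ge1$ in a ball of radius $\delta$ contained in $\Omega\cap Q_1$, then $w\ge c_\delta W$ in $Q_{1/2}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $D=\Omega\cap Q_1$ and $S=\{x+\rho\theta:\ x\in\overline D,\ \theta\in\Sigma,\ C\le\rho\le2C\}$, with $C$ so large that $S$ is at distance at least $1$ from $D$ and from $\partial\Omega$. Then $S\subset\Omega$, and $K(S-x)\ge c$ for $x\in D$. As $W\ge c$ on $S$, Lemma \ref{lem-comp}(a) gives $W\ge cT_D$. Lemma \ref{lem-comp}(b) gives the opposite bound, and then (b).

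In (c), join the ball to each point of $S$ by a curve that goes up, across and down. If $R_0$ is large, these curves stay at distance $\delta/2$ from the complement of $\Omega\cap Q_{R_0}$. Lemma \ref{lem-chain} bounds $w$ from below on $S$, and Lemma \ref{lem-comp}(a) concludes.
\end{proof}

By scaling, the proposition applies to every $V^{z,r}$.

\subsection{Proof of Theorem \ref{thm-bhp}}

Replace $g$ by its periodization, and assume $\|u\|_\infty+\|f\|_\infty\le1$. Proposition \ref{prop-two}(b) at scale $\frac18$ gives $|u|\le CV$ in $Q_{7/8}$. After multiplying $u$ by $c1_{Q_{7/8}}$, we may assume that $|u|\le V$ in $\R^n$ and $|Lu|\le1$ in $\Omega\cap Q_{3/4}$.

Fix $z\in\partial\Omega\cap Q_{1/2}$, and let $o(\rho)$ be the oscillation of $u/V$ in $\Omega\cap Q_\rho(z)$. We claim that
\begin{equation}\label{osc}
o(\rho)\le C_1\rho^\alpha\qquad\text{for all }\rho>0,
\end{equation}
for some $\alpha\le(2s-\beta)/2$. If $C_1$ is large, this is trivial for $\rho\ge1/(16R_0)$. Let $r\le1/(8R_0)$ and suppose that \eqref{osc} holds for $\rho\ge r/2$. We prove it for $\rho\ge r/4$.

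Let $R\gg R_0$, let $a$ be the infimum of $u/V$ in $\Omega\cap Q_{Rr}(z)$, and set
\[w_1(x)=\frac{(u-aV)(z+rx)}{C_1(Rr)^\alpha m_z(r)},\qquad w_2=V^{z,r}-w_1 .\]
Both functions are nonnegative in $Q_R$. Outside $Q_R$ they satisfy $|w_i|\le C(|x|/R)^\alpha|x|^\beta$. Since $m_z(r)\ge cr^\beta$, we have in the rescaled domain, within $Q_{R_0}$,
\[|Lw_i|\le C/C_1,\qquad Lw_i^+\le C/C_1+CR^{\beta-2s}.\]
One of the $w_i$ is at least $c$ at $e_n/2$. By (F4) it is at least $c/2$ in $B_\delta(e_n/2)$, with $\delta$ independent of $R$, $C_1$ and $\alpha$. Fix $R$ and $C_1$ so large that Proposition \ref{prop-two}(c) applies. Then $w_i\ge c_2V^{z,r}$ in $Q_{1/2}$. Hence, if $\alpha$ is small,
\[o(r/2)\le(1-c_2)C_1(Rr)^\alpha\le C_1(r/4)^\alpha .\]
This proves \eqref{osc}.

Now let $x_0=z+re_n\in Q_{1/2}$ and $a=u(x_0)/V(x_0)$. Applying (F4) to $u-aV$ and to $V$ in $B_{2cr}(x_0)$, and using \eqref{osc} and \eqref{growth}, we find $[u/V]_{C^\alpha(B_{cr}(x_0))}\le C$. With \eqref{osc}, this gives $\|u/V\|_{C^\alpha(\Omega\cap Q_{1/2})}\le C$. The same bound holds for $v/V$.

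Finally, $v\ge\delta_0/2$ in a ball around $e_n/2$, by (F4). Lemma \ref{lem-chain} and Proposition \ref{prop-two}(c) at scale $1/(8R_0)$ then give $v\ge c(\delta_0)V$ in $Q_{1/2}$. The theorem follows on dividing $u/V$ by $v/V$. \qed

\section{A Rellich identity}\label{s4}

In this section and the next, $g$ is periodic. We denote by $\T$ the corresponding torus, endowed with its \emph{probability} measure. Put
\[q(x',t)=t^{-s}V(x',g(x')+t),\qquad N=(-\nabla g,1).\]
We shall prove the following, for every $s\in(0,1)$.

\begin{prop}\label{prop-rell}
For all $z'\in\R^{n-1}$ and $0<h\le r$,
\begin{equation}\label{L2}
\fint_{B'_r(z')}q(x',h)^2dx'\le Cq(z',r)^2 .
\end{equation}
For almost every $x'$, the limit $k(x')=\lim_{t\to0}q(x',t)$ exists, and $V/d^s$ tends nontangentially to $k|N|^s$ at $(x',g(x'))$. Moreover,
\begin{equation}\label{rell}
\int_\T A(N)k^2\le A(e_n).
\end{equation}
\end{prop}

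Estimates on $\T$ can always be localized. Given $z\in\partial\Omega$ and $r>0$, let $\tilde q$ correspond to the periodization of the graph that bounds $(\Omega-z)/(4r)$. Proposition \ref{prop-two}(a), applied to both domains, gives
\begin{equation}\label{loc}
q(z'+4rx',4rh)\asymp q(z',r)\,\tilde q(x',h)\qquad\text{for }|x'|\le\tfrac14,\ 0<h\le\tfrac14 .
\end{equation}

By Lemma \ref{lem-comp}(c), $LV$ is a nonnegative measure supported in $\R^n\setminus\Omega$. For $h>0$ define
\[\m_h=h^{-1}V(\cdot+he_n)\,LV .\]
This measure is supported in $\{g-h\le x_n\le g\}$. We express it as a flux. Let $D_hU=(U(\cdot+he_n)-U)/h$, let $D_0U=\partial_nU$, and set
\[\mathcal F_h(U,\varphi)=\pv\int K(dy)\int\bigl(\varphi(x)-\varphi(x+y)\bigr)U(x+y)\,D_hU(x)\,dx .\]
Here either $\varphi\in C_c^\infty(\R^n)$, or $\varphi=\varphi(x_n)\in C_c^\infty(\R)$. In the second case $U$ is periodic and integrals in $x'$ are means over a period. We consider continuous functions $U$, nondecreasing in $x_n$, such that
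\begin{equation}\label{H}
0\le U\le C_0(1+|x|)^\beta,\qquad\int\sup_{x_n}1_{\mathcal O}(x)|U(x+y)-U(x)|\,dx'\le C_0|y|^s\log\frac2{|y|}
\end{equation}
for $|y|\le1$, where $\mathcal O$ is a neighborhood of $\operatorname{supp}\nabla\varphi$.

\begin{lem}\label{lem-flux}
Let $U_j$ satisfy \eqref{H} uniformly. If $U_j\to U$ locally uniformly and $h_j\to h\ge0$, then $\mathcal F_{h_j}(U_j,\varphi)\to\mathcal F_h(U,\varphi)$. If $V$ satisfies \eqref{H}, then $\int\varphi\,d\m_h=\mathcal F_h(V,\varphi)$ for $h>0$.
\end{lem}

\begin{proof}
The nonnegative measures $D_{h_j}U_j$ converge weakly to $D_hU$, so the inner integral converges for each $y$. On a vertical unit segment near $x$ these measures have mass at most $C(1+|x|)^\beta$. Thus the inner integral is $O(|y|^\beta)$ for large $y$. For small $y$, the sum of its values at $y$ and $-y$ is $O(|y|^2+|y|^{1+s}\log(2/|y|))$, by \eqref{H}. Dominated convergence gives the first assertion.

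For smooth $U$, the symmetry of $K$ gives
\[\int\varphi\,\bigl(U(\cdot+he_n)\,LU-U\,LU(\cdot+he_n)\bigr)=h\,\mathcal F_h(U,\varphi).\]
Apply this to mollifications of $V$ and pass to the limit. The second term on the left disappears, because $V=0$ on the support of $LV(\cdot+he_n)$.
\end{proof}

For a constant vector $N=(-p,1)$ we have $L(x\cdot N)_+^s=cA(N)|x\cdot N|^{-s}1_{\{x\cdot N<0\}}$, by homogeneity. Computing $\m_h$ for this function and letting $h\to0$, we obtain
\begin{equation}\label{flat}
\mathcal F_0\bigl((x\cdot N)_+^s,\varphi\bigr)=c_sA(N)\int\varphi(x',p\cdot x')\,dx',
\end{equation}
where $c_s>0$ depends only on $s$.

\begin{proof}[Proof of Proposition \ref{prop-rell}]
\emph{Step 1.} Take $\varphi(x_n)$ equal to $1$ near $0$. The functions $U_R=R^{-s}V(R\,\cdot)$ converge to $(x_n)_+^s$ as $R\to\infty$. They satisfy \eqref{H} by (F4), since $\mathcal O$ can be taken away from the boundary. For large $R$ we have $\m_h(\T\times\R)=\mathcal F_{h/R}(U_R,\varphi)$. Therefore
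\begin{equation}\label{mass}
\m_h(\T\times\R)=c_sA(e_n)\qquad\text{for all }h>0 .
\end{equation}
Let $z\in\partial\Omega$ and $x=z-te_n$ with $0<t<h/2$. Then $V(x+he_n)\ge cm_z(h)$. The jumps of length comparable to $h$ with direction in $\Sigma$ give $LV(x)\ge ch^{-2s}m_z(h)$. So \eqref{mass} implies
\begin{equation}\label{L2T}
\int_\T q(\cdot,h)^2\le C,
\end{equation}
and \eqref{L2} follows from \eqref{loc}.

\emph{Step 2.} Let $t=x_n-g(x')$. We have
\begin{equation}\label{incr}
|V(x+y)-V(x)|\le C|y|^s\,q\bigl(x',\max\{t,|y|\}\bigr),
\end{equation}
by \eqref{growth} if $t\le C|y|$ and by (F4) otherwise. Bound the supremum of the right-hand side over $t\le C$ by the sum over the dyadic heights between $|y|$ and $1$, and use \eqref{L2}. This shows that the functions $V^{z,r}$ satisfy \eqref{H} uniformly, for any bounded $\mathcal O$. By Lemma \ref{lem-flux}, $\m_h$ converges weakly as $h\to0$ to a measure $\m$ on $\partial\Omega$, and $\int\varphi\,d\m=\mathcal F_0(V,\varphi)$. Its mass is given by \eqref{mass}.

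\emph{Step 3.} At almost every $z'$, the function $g$ is differentiable and the projection of $\m$ on $\R^{n-1}$ has a finite Lebesgue density $\m'(z')$. Let $z=(z',g(z'))$. By \eqref{growth} and (F5), $V^{z,r}\to(x\cdot N)_+^s$ locally uniformly as $r\to0$, where $N=N(z')$. By scaling,
\[q(z',r)^2\,\mathcal F_0(V^{z,r},\varphi)=r^{1-n}\int\varphi\Bigl(\frac{x-z}r\Bigr)d\m(x).\]
Take $\varphi\ge0$ with $\varphi(0)>0$. Lemma \ref{lem-flux} and \eqref{flat} yield $c_sA(N)q(z',r)^2\to\m'(z')$. This proves the existence of $k$, and also \eqref{rell}. The nontangential convergence follows from the convergence of $V^{z,r}$.
\end{proof}

\section{A logarithmic estimate}\label{s5}

We now come to the main step towards Theorem \ref{thm-dahl}.

\begin{prop}\label{prop-log}
Let $s>\frac14$, and let $g$ be smooth and periodic. Then $\int_\T\log k\ge-C$, where $C$ depends on $g$ only through $M$.
\end{prop}

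Throughout the section we use the coordinates $(x',t)$, with $t=x_n-g(x')$. The change of variables is bi-Lipschitz and preserves volume. Translation by $y$ becomes
\[(x',t)\mapsto(x'+y',t+b),\qquad b=b(x',y)=y_n-g(x'+y')+g(x'),\qquad|b|\le(1+M)|y| .\]
Since $s>\frac14$, we can fix $\gamma$ with
\[\max\{s,\tfrac12\}<\gamma<\min\{2s,1\},\qquad\text{and we set}\quad F(a)=|a|^\gamma\operatorname{sgn}a .\]

\subsection{Square function estimates for the slopes}

We write $\|\cdot\|$ for the norm of $L^2(\T)$. For a family $(\chi_\tau)_{\tau>0}$ of functions on $\T$, let $\tn{\chi_\tau}^2=\int_0^\infty\|\chi_\tau\|^2\frac{d\tau}\tau$. The symbol $\nabla$ denotes the gradient in $(x',\tau)$, and $\nabla'$ the gradient in $x'$. For $\rho>0$ and $z\in\R^{n-1}$,
\begin{equation}\label{path}
\tn{\chi_{\rho\tau}(\cdot+\tau z)-\chi_\tau}\le C\log\bigl(2+|z|+\rho+\rho^{-1}\bigr)\,\tn{\tau\nabla\chi_\tau}.
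\end{equation}
To see this, join the two points by a path that moves horizontally only at height $(1+|z|)\tau$, and use Minkowski's inequality.

Let $g_\tau$ be the Poisson extension of $g$. For $\theta\in S^{n-1}$ set $\sigma_\tau=\theta_n-\theta'\cdot\nabla'g_\tau$. With the identity in place of $F$, the next lemma is an estimate of the type proved by Dorronsoro \cite{Do}. We need it for $F$, which is not Lipschitz at the slopes where $\theta$ is tangent to the graph.

\begin{lem}\label{lem-sq}
For all $\theta\in S^{n-1}$, $z\in\R^{n-1}$ and $r\ne0$,
\[\tn{\tau\nabla F(\sigma_\tau)}\le C,\qquad\tn{F\Bigl(\frac{b(\cdot+\tau z,\tau r\theta)}{\tau r}\Bigr)-F(\sigma_\tau)}\le C\log\bigl(2+|z|+|r|+|r|^{-1}\bigr).\]
\end{lem}

\begin{proof}
The first bound is a classical computation \cite[Chapter IV]{St}. The function $\sigma$ is harmonic in $(x',\tau)$ and bounded by $1+M$, and $2\gamma>1$. After the usual regularization of $|\cdot|^{2\gamma}$, one finds that $J(\tau)=\int_\T|\sigma_\tau|^{2\gamma}$ satisfies $J''\ge c\|\nabla F(\sigma_\tau)\|^2$. A bounded nonnegative convex function satisfies $\int_0^\infty\tau J''\le J(0)$.

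For the second bound, fix $\gamma_1\in(\frac12,\gamma)$ and let $F_1(a)=|a|^{\gamma_1}\operatorname{sgn}a$. The first bound holds for $F_1$ as well. Denote by $u$ the difference quotient in the statement and by $l$ the logarithm. For $j\ge0$, let $u_j$ be the same quotient with $g$ replaced by $g_{2^{-j}|r|\tau}$.

The function $u-u_j$ is obtained from $g$ by a Fourier multiplier of modulus at most $C|\xi|\min\{1,w^{-1}\}\min\{1,2^{-j}w\}$, where $w=|r|\tau|\xi|$. By Plancherel's theorem,
\[\tn{u-u_j}\le C(1+j)2^{-j}.\]
On the other hand, $u_j$ is the mean of $\sigma_{2^{-j}|r|\tau}$ over a segment. By homogeneity,
\[|F_1(a)-F_1(a')|^2\asymp|a|^{2\gamma_1}-|a'|^{2\gamma_1}-2\gamma_1|a'|^{2\gamma_1-1}\operatorname{sgn}(a')\,(a-a'),\]
and the right-hand side is convex in $a$. Jensen's inequality and \eqref{path} thus give
\[\tn{F_1(u_j)-F_1(\sigma_\tau)}\le C(j+l).\]

Let $\pi_j$ be the truncation at the levels $\pm(1+M)2^{-j}$. Comparing derivatives, we see that for $|a|,|a'|\le1+M$,
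\begin{gather*}
|F(a)-F(a')|\le C\sum_{j\ge0}2^{j(1-\gamma)}|\pi_j(a)-\pi_j(a')|,\\
|\pi_j(a)-\pi_j(a')|\le\min\bigl\{|a-a'|,\ C2^{-j(1-\gamma_1)}|F_1(a)-F_1(a')|\bigr\}.
\end{gather*}
Inserting $\pi_j(u_j)$ in the $j$-th term, we conclude that
\[\tn{F(u)-F(\sigma_\tau)}\le C\sum_{j\ge0}\bigl((1+j)2^{-j\gamma}+(j+l)2^{-j(\gamma-\gamma_1)}\bigr)\le Cl .\qedhere\]
\end{proof}

Let $a_\tau=A(-\nabla'g_\tau,1)=\int|\sigma_\tau|^{2s}d\mu$. Then $a_\tau\asymp1$. Since $2s>\gamma$, the lemma gives
\begin{equation}\label{a}
\tn{\tau\nabla a_\tau}\le C .
\end{equation}

\subsection{Freezing the slope}

Let $\phi=t_+^s$ and $\psi=\partial_t\phi$, and consider the bilinear form
\[\B(\chi,w)=\pv\int K(dy)\int_{\T\times\R}\chi(x)\psi(x)\phi(x+y)\bigl(w(x+y)-w(x)\bigr)dx .\]
Fix $0\le\eta\in C_c^\infty(1,2)$ with $\int\eta\,\frac{dt}t=1$, and let $\Theta(t)=\int_t^\infty\eta(t')\frac{dt'}{t'}$. Thus $\Theta=1$ for $t\le1$ and $\Theta=0$ for $t\ge2$. A \emph{weight} is a function
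\[\chi(x',t)=\int_0^\infty\eta(t/\tau)\chi_\tau(x')\frac{d\tau}\tau,\qquad\text{with}\quad|\chi_\tau|+\tau|\nabla'\chi_\tau|\le C,\quad\tn{\tau\nabla\chi_\tau}\le C .\]
An \emph{atom at scale $\tau$} is a function $w=\Theta(t/\tau)f(x')+w_0(x',t)$, with $w_0$ supported in $\{\tau\le t\le2\tau\}$. For $\tau=1$ we set $[w]_1=\|f\|_{H^2(\T)}+\|w_0\|_{H^s(\T\times\R)}$. In general, $[w]_\tau$ is this quantity computed after the dilation that takes $\tau$ to $1$. Since $\T$ always has measure one, $\B$ is invariant under dilations.

\begin{lem}\label{lem-main}
For each weight $\chi$ there are numbers $\epsilon_\tau$ with $\int_0^\infty\epsilon_\tau^2\frac{d\tau}\tau\le C$ such that, for every atom $w$ at scale $\tau$,
\begin{equation}\label{main1}
\Bigl|\B(\chi,w)+c_*\int_\T\chi_\tau a_\tau f\Bigr|\le\epsilon_\tau[w]_\tau .
\end{equation}
Here $c_*>0$ depends only on $s$ and $\eta$. If $f=0$, then also
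\begin{equation}\label{main2}
\Bigl|\int_{\T\times\R}w\,\psi\,L\phi\Bigr|\le\epsilon_\tau[w]_\tau .
\end{equation}
\end{lem}

\begin{proof}
We rescale so that $\tau=1$, and assume $[w]_1=1$. We call a quantity \emph{negligible} if it is bounded by an expression in $g$ and $\chi$ which, as a function of the original scale $\tau$, has norm at most $C$ in $L^2(d\tau/\tau)$. This will always be checked by Minkowski's inequality, \eqref{path} and Lemma \ref{lem-sq}. The computations may be done first with $K$ restricted to $\{|y|>\epsilon\}$. All bounds are uniform in $\epsilon$ and pass to the limit by dominated convergence.

Let $r_0=1/(8+8M)$. We call a jump short if $|y|\le r_0$, and long otherwise. For short jumps, $|b|\le\frac18$. Put $\varrho(x')=|f(x')|+\|w_0(x',\cdot)\|_{H^s(\R)}$, so that $\|\varrho\|\le C$.

\smallskip
\emph{Step 1: freezing the weight.} We claim that for $e\in H^1(\T)$ and $\rho>0$,
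\begin{equation}\label{off}
\bigl|\B(\eta(t/\rho)e,w)\bigr|\le C\min\{\rho,\rho^{-1}\}^{s-1/4}\bigl(\|e\|+1_{[1/4,4]}(\rho)\|\nabla'e\|\bigr).
\end{equation}

Let $\rho<\frac14$. Then $\int\eta(t/\rho)\psi\,dt\le C\rho^s$. Short jumps see only $f$. Writing $\phi(t+b)=\phi(t)+O(|y|^s)$ and using $f\in H^2$, we find that they contribute $O(\rho^s\|e\|)$. So do the terms of the long jumps that contain $f$. For the remaining term we use the embedding $H^s(\R)\subset L^4(\R)$:
\[\int\eta(t/\rho)\psi(t)\,|(\phi w_0)(x'+y',t+b)|\,dt\le C\rho^{s-1/4}\varrho(x'+y').\]

If $\rho>4$, only jumps with $|y|\ge c\rho$ occur, and they contribute $O(\rho^{-1-s}\|e\|)$.

If $\frac14\le\rho\le4$, the long jumps contribute $O(\|e\|)$. With $U=\eta(t/\rho)e\psi$, the short ones give
\[\frac12\iint\bigl(U(x)\phi(x+y)-U(x+y)\phi(x)\bigr)\bigl(w(x+y)-w(x)\bigr)dx\,K(dy).\]
The first factor is supported in $\{t\ge\frac18\}$. There, the $L^2$ norms of the two factors are at most $C|y|\|e\|_{H^1}$ and $C|y|^s$. This proves \eqref{off}.

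Since $\chi-\chi_1=\int\eta(t/\rho)(\chi_\rho-\chi_1)\frac{d\rho}\rho$, it follows that $\B(\chi,w)-\B(\chi_1,w)$ is negligible.

\smallskip
\emph{Step 2: the main term.} For $b\in\R$ define
\[\Psi(x',b)=\int w(x',t)\phi(t)\psi(t+b)\,dt,\qquad\Phi(x',b)=\int w(x',t)\psi(t)\phi(t+b)\,dt,\]
and $G=\Psi-\Phi$. Changing $(x,y)$ into $(x+y,-y)$ in the term that contains $w(x+y)$, we get
\begin{equation}\label{Bform}
\B(\chi_1,w)=\pv\int K(dy)\int_\T\Bigl\{\bigl(\chi_1(x'+y')-\chi_1(x')\bigr)\Psi(x',b)+\chi_1(x')G(x',b)\Bigr\}dx',
\end{equation}
with $b=b(x',y)$. Following the two parts of $w$, write $G=f(x')G_1(b)+G_0(x',b)$, and likewise for $\Psi$ and $\Phi$.

The function $\Psi_1$ is bounded, and
\[|\Psi_1'(b)|+|\Phi_1'(b)|\le C\int_0^2t^{s-1}(t+b)_+^{s-1}dt\le C|b|^{\gamma-1}.\]
Moreover,
\[G_1(b)+G_1(-b)=-s\int b\,\bigl(\Theta(t)-\Theta(t+b)\bigr)\,t_+^{s-1}(t+b)_+^{s-1}dt .\]
This even function is nonpositive and not identically zero. It is smooth and $O(b^2)$ for $|b|\le\frac18$.

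The functions $\Psi_0$ and $\Phi_0$ vanish for $b\le-2$. For $b\ge-\frac12$ they are smooth in $b$, with $j$-th derivative at most $C_j\varrho(x')(1+|b|)^{s-j}$. After multiplication by a cutoff, $\psi$ and $\phi$ have Fourier transforms that are $O((1+|\xi|)^{-s})$. Hence $\Psi_0(x',\cdot)$ and $\Phi_0(x',\cdot)$ have norm at most $C\varrho(x')$ in $H^{2s}(-3,2)$. As $2s>\frac12$, they are bounded by $C\varrho(x')$ there.

Let $b^0=y_n-\nabla'g_1(x')\cdot y'$. If $y=r\theta$, then $b^0=r\sigma$, where $\sigma=\sigma_1(x')$. By (F3),
\[\pv\int G_0(x',b)|b|^{-1-2s}db=0 .\]
The corresponding integral of $G_1$ is a negative constant. By scaling in $r$,
\[\pv\int G(x',b^0)K(dy)=-c_*a_1(x')f(x').\]
It remains to show that the first term in \eqref{Bform} is negligible, and that so is the error made in replacing $b$ by $b^0$ in the second.

We begin with the first term. For long jumps, use $|\Psi|\le C\varrho$ and \eqref{path}. For short jumps, $\Psi(x',b)=\Psi(x',0)+O(\varrho|y|^\gamma)$. In the part containing $\Psi(\cdot,0)\in H^s(\T)$, add the contributions of $y$ and $-y$, and move one difference onto $\Psi(\cdot,0)$. The integrand is then $O(|y|^{1+s}\|\nabla'\chi_1\|)$, which suffices.

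For the second term we use the notation
\[\Delta(x',y)=|F(b/r)-F(\sigma)|,\qquad\text{so that}\quad|F(b)-F(b^0)|=|r|^\gamma\Delta .\]

\smallskip
\emph{Step 3: short jumps.} For $|b|\le\frac18$, the function $\chi_1G$ is the sum of two terms of the form $P(x')H(b)$ and a remainder whose $b$-derivative is $O(\varrho|b|)$. Here $\|P\|_{H^s(\T)}\le C$, and $H$ is either the identity or the odd part of $G_1$. In both cases $H$ is odd and $|H(a)-H(a')|\le C|F(a)-F(a')|$. The remainder produces an error $O(r^2\|\Delta(\cdot,y)\|)$.

Let $Z_y=H(b(\cdot,y))$ and $Z_y^0=H(b^0)$. Since $Z_y^0$ is odd in $y$, its principal value vanishes. Since $Z_{-y}=-Z_y(\cdot-y')$, we have
\[\int_\T P\,(Z_y+Z_{-y})=\int_\T\bigl(P-P(\cdot+y')\bigr)(Z_y-Z_y^0)+\int_\T P\,\bigl(Z_y^0-Z_y^0(\cdot-y')\bigr).\]
This is bounded by $C|r|^{s+\gamma}\|\Delta(\cdot,y)\|+C|r|^{1+\gamma}\|\nabla'F(\sigma)\|$. All the exponents are larger than $2s$, so the short jumps are negligible.

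\smallskip
\emph{Step 4: long jumps.} Let $\Gamma$ be the product of $G_0$ with a smooth function of $b$ that equals $1$ for $b\le0$ and $0$ for $b\ge1$. Then $|\partial_b(G-\Gamma)|\le C\varrho|b|^{\gamma-1}$. So $G-\Gamma$ produces an error $O(\varrho|r|^\gamma\Delta)$, which is negligible because $\gamma<2s$.

The function $\Gamma(x',\cdot)$ is supported in $[-2,1]$. Its $H^{2s}$ norm, its supremum, and its Lipschitz constant on $[-\frac12,\infty)$ are at most $C\varrho$. Hence $|\Gamma(x',b)-\Gamma(x',b^0)|\le C\varrho|r|^\gamma\Delta$ whenever $b^0\notin[-4,-\frac14]$. Take $\omega\in C_c^\infty(-5,-\frac15)$ equal to $1$ on this interval, and note that $\omega(r\sigma)=0$ for short jumps. For each $\theta$ and $x'$ we are left with
\begin{equation}\label{rest}
\Bigl|\int\bigl(\Gamma(x',b)-\Gamma(x',r\sigma)\bigr)\frac{\omega(r\sigma)\,dr}{|r|^{1+2s}}\Bigr|\le C\varrho(x')\Bigl(\int_\R\frac{|J(x',\xi)|^2}{(1+|\xi|)^{4s}}\,d\xi\Bigr)^{1/2}.
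\end{equation}
Here we used Fourier inversion in $b$, and
\[J(x',\xi)=\int e^{i\xi\sigma r}Y(r)\,dr,\qquad Y(r)=\bigl(e^{i\xi(b(x',r\theta)-r\sigma)}-1\bigr)\frac{\omega(r\sigma)}{|r|^{1+2s}}.\]

We may assume $\sigma\neq0$. Let $R\ge1/(1+M)$ be the power of $2$ with $1\le R|\sigma|<2$. Then $Y$ is supported in $\{R/10\le|r|\le5R\}$, and
\[\min\{1,R|u-\sigma|\}\le CR^\gamma|F(u)-F(\sigma)|\qquad\text{for all }u\in\R.\]
Let $h=R/\max\{|\xi|,100\}$. If $|\xi|\le100$, we use $|J|\le\int|Y|$. Otherwise $1\le|\xi\sigma h|<2$, and therefore $|J|\le C\int|Y(r+h)-Y(r)|\,dr$. In this difference, the phase changes by $\xi\,(b(x'+r\theta',h\theta)-h\sigma)$, and the last factor of $Y$ changes by $O(R^{-1-2s}/|\xi|)$. In both cases we obtain
\[|J(x',\xi)|\le CR^{\gamma-2s}\fint_{R/20\le|r|\le6R}\Bigl(\Delta(x',r\theta)+\Bigl|F\Bigl(\frac{b(x'+r\theta',h\theta)}h\Bigr)-F(\sigma)\Bigr|\Bigr)dr .\]
Sum the right-hand side over all dyadic $R\ge1/(1+M)$, so that $R$ and $h$ no longer depend on $x'$ or $\tau$. Lemma \ref{lem-sq} then gives $\tn{J(\cdot,\xi)}\le C\log(2+|\xi|)$. Since $4s>1$, the integral of \eqref{rest} in $x'$ and $\theta$ is negligible. This proves \eqref{main1}.

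Finally, the integral in \eqref{main2} equals $\pv\int K(dy)\int_\T(\Phi_0(x',b)-\Phi_0(x',0))\,dx'$. The function $\Phi_0(x',b)-\Phi_0(x',0)$ has vanishing principal value against $|b|^{-1-2s}$, by (F3). The error made in replacing $b$ by $b^0$ is estimated by Steps 3 and 4, applied to $\Phi_0$ instead of $G_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-log}}

Let $\ell=\log q$, so that $V=\phi e^\ell$ in $\Omega$, and define
\[\mathcal D=\int_{\T\times(0,\infty)}t^{2s-1}\int_{|y|\le r_0t}|\ell(x+y)-\ell(x)|^2K(dy)\,dx .\]

\emph{Step 1: qualitative facts.} In this step constants may depend on $g$. Let $D\subset\Omega$ be a bounded smooth domain that coincides with $\Omega$ near a given boundary point. By \cite[Theorem 1.2]{RS}, $T_D/d^s$ is H\"older continuous near that point, and it is bounded below by comparison in interior balls. By Section \ref{s3}, $T_D/V$ is also H\"older continuous and bounded below there. Thus $\ell$ is bounded and H\"older continuous up to $t=0$. Also, $\ell=O(1/t)$ as $t\to\infty$.

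By \eqref{incr} and (F4), $\ell\in C^{2s+\epsilon}_{\rm loc}(\Omega)$. Interpolating with (F4), we find $a>s$ and $\delta>0$ such that the scale invariant $C^a$ seminorm of $\ell$ at height $t$ is $O(\min\{t,1/t\}^\delta)$. Hence $\mathcal D<\infty$. These bounds also justify the exchanges of integrals below.

\smallskip
\emph{Step 2: decomposition into atoms.} Let $S_\tau$ be convolution in $x'$ with a smooth probability density of compact support, dilated to scale $\tau$. Put $\ell_\tau=S_\tau\int\eta(t/\tau)\ell(\cdot,t)\frac{dt}t$. Since $\tau\partial_\tau\Theta(t/\tau)=\eta(t/\tau)$, we have for $t>0$
\[\ell=\int_0^\infty w_\tau\frac{d\tau}\tau,\qquad w_\tau=-\Theta(t/\tau)\,\tau\partial_\tau\ell_\tau+\eta(t/\tau)(\ell-\ell_\tau).\]
We claim that
\begin{equation}\label{coer}
\int_0^\infty[w_\tau]_\tau^2\frac{d\tau}\tau\le C\mathcal D .
\end{equation}
All derivatives of $\ell_\tau$ are integrals of $\ell$ against smooth kernels of mean zero. So $[w_1]_1^2$ is bounded by a multiple of the integral of $|\ell(x+y)-\ell(x)|^2|y|^{-n-2s}$ over $\frac12<t<4$ and $|y|\le c$. Here $c$ can be any small constant, by chaining.

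We pass from this kernel to $K$ in the standard way; compare \cite{DK}. By \eqref{nondeg}, we have $|\det(\theta_1,\dots,\theta_n)|\ge c$ on a set of $\mu^{\otimes n}$-measure at least $c$. For such a basis write $y=\sum r_i\theta_i$, and split the increment of $\ell$ into $n$ increments. In the $i$-th one, translate $x$ and integrate $|y|^{-n-2s}$ in the other coordinates, which gives $C|r_i|^{-1-2s}$. Averaging over the bases, rescaling and integrating in $\tau$, we obtain \eqref{coer}.

\smallskip
\emph{Step 3: testing the equation.} Let $c_\tau=S_\tau(1/a_\tau)\asymp1$. By \eqref{a},
\[\tn{c_\tau a_\tau-1}+\tn{\tau\nabla c_\tau}\le C .\]
Let $\zeta\in C_c^\infty(0,\infty)$ satisfy $0\le\zeta\le1$, $|\tau\zeta'|\le C$ and $\int|\zeta'|\le2$. Let $\chi\ge0$ be the weight given by $\chi_\tau=\zeta(\tau)c_\tau$. We multiply $LV=0$ by $\chi\psi e^{-\ell}$ and integrate. With $E(z)=e^z-1-z\ge0$, the result is
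\begin{equation}\label{test}
\iint\chi(x)\psi(x)\phi(x+y)\,E\bigl(\ell(x+y)-\ell(x)\bigr)K(dy)\,dx+\B(\chi,\ell)+\int\chi\psi L\phi=0 .
\end{equation}

Let us check that the last term is bounded. Since $\psi=\partial_n\phi$, and $L$ is symmetric and commutes with $\partial_n$,
\[\B(1,\chi)=\int\psi\bigl(L(\chi\phi)-\chi L\phi\bigr)=-2\int\chi\psi L\phi-\frac1s\int(t\partial_t\chi)\,\psi L\phi .\]
We have
\[t\partial_t\chi=\int_0^\infty\eta(t/\tau)\,\tau\partial_\tau\chi_\tau\frac{d\tau}\tau,\qquad\chi=-\int_0^\infty\Theta(t/\tau)\,\tau\partial_\tau\chi_\tau\frac{d\tau}\tau .\]
Both integrands are atoms of norm at most $C(|\tau\zeta'|+\|\tau\nabla a_\tau\|)$. By \eqref{main2}, the term containing $t\partial_t\chi$ is $O(1)$. By \eqref{main1},
\[\B(1,\chi)=c_*\int_0^\infty\!\!\int_\T\frac{\partial_\tau(\zeta c_\tau)}{c_\tau}\,dx'd\tau+O(1)=c_*\int_0^\infty\!\!\int_\T\zeta'(1-\log c_\tau)\,dx'd\tau+O(1)=O(1).\]
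Hence $\int\chi\psi L\phi=O(1)$.

Next, \eqref{main1} and \eqref{coer} give
\[\B(\chi,\ell)=c_*\int_0^\infty\zeta(\tau)\,\frac d{d\tau}\Bigl(\int_\T\ell_\tau\Bigr)d\tau+O(\mathcal D^{1/2}).\]
Now let $\zeta$ increase to $1$. The last integral tends to $-\int_\T\log k$, and $\chi$ increases to a function that is bounded below. In the first term of \eqref{test}, keep only the pairs of points whose distance is at most $r_0$ times the larger of their heights, and symmetrize. Since $E(z)+E(-z)\ge z^2$, that term is at least $c\mathcal D$ in the limit. Therefore
\[c_*\int_\T\log k\ \ge\ c\mathcal D-C\mathcal D^{1/2}-C\ \ge\ -C' ,\]
and the proposition is proved. \qed

\section{Boundary regularity in Lipschitz domains}\label{s6}

We can now complete the proofs of the two remaining theorems.

\begin{proof}[Proof of Theorem \ref{thm-dahl}]
Suppose first that $g$ is smooth and periodic. By \eqref{L2} and Jensen's inequality, $\log q(z',h)\ge\fint_{B'_h(z')}\log k-C$. Averaging in $z'$ and using Proposition \ref{prop-log}, we get
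\[\int_\T\log q(\cdot,h)\ge-C\qquad\text{for all }h>0 .\]
This inequality extends to all periodic $M$-Lipschitz functions by mollification. Indeed, if $|g-\tilde g|\le\epsilon$, then $V(\cdot-\epsilon e_n)\le\tilde V\le V(\cdot+\epsilon e_n)$ by Lemma \ref{lem-V}. Combined with \eqref{L2T}, it gives $\int_\T|\log q(\cdot,h)|\le C$.

We localize by \eqref{loc} and let $h\to0$. Fatou's lemma gives, for every ball $B'=B'_r(z')$,
\[\fint_{B'}\Bigl|\log\frac k{q(z',r)}\Bigr|\le C .\]
In particular, $k>0$ almost everywhere. By \eqref{L2} and Jensen's inequality,
\begin{equation}\label{RH}
\Bigl(\fint_{B'}k^2\Bigr)^{1/2}\le Cq(z',r)\le C^2\fint_{B'}k .
\end{equation}
By Gehring's lemma \cite{Ge}, \eqref{RH} remains true with some $p>2$ in place of $2$. It also shows that $\sup_{r<1}q(\cdot,r)$ is controlled by the Hardy--Littlewood maximal function of $k$, and hence belongs to $L^p(\T)$.

Apply all this to the periodization of the graph in the theorem. By Section \ref{s3}, in $\Omega\cap Q_{1/2}$ the quotient $v/V$ is H\"older continuous and bounded above and below, and $|u|\le C(\|u\|_\infty+\|f\|_\infty)V$. The theorem follows from \eqref{RH} and Proposition \ref{prop-rell}.
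\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ae}]
By linearity we may assume $f\le0$. Then $u\ge0$, and $Lu\ge-\|f\|_\infty$ in $\R^n$ by Lemma \ref{lem-comp}(c). Let $M=M_0$, so that \eqref{cone} holds in every orthonormal system of coordinates.

By Rademacher's theorem, $\partial\Omega$ is covered, up to a null set, by countably many sets $E\subset\partial\Omega$ of the following kind. After a rigid motion and a dilation, $0\in E\subset Q_{1/4}$, and for every $z\in E$,
\[(z+\mathcal C_M)\cap Q_1\subset\Omega,\qquad(z-\mathcal C_M)\cap Q_1\cap\Omega=\emptyset .\]
Let $\Omega_{\rm in}$ and $\Omega_{\rm out}$ be the epigraphs of the periodizations of
\[\inf_{z\in E}\bigl(z_n+M|x'-z'|\bigr)\qquad\text{and}\qquad\sup_{z\in E}\bigl(z_n-M|x'-z'|\bigr).\]
Then $\Omega_{\rm in}\subset\Omega\subset\Omega_{\rm out}$ inside $Q_1$, and the three boundaries contain $E$. At almost every point of $E$ they have a common tangent plane.

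(a) Let $V$ correspond to $\Omega_{\rm out}$. By Proposition \ref{prop-rell}, it suffices to show that $u/V$ has a finite nontangential limit at each $z\in E$ with a common tangent plane. We adapt a well known argument of Caffarelli; see \cite[Chapter 11]{CS}.

By Proposition \ref{prop-two}(b), the upper limit $a$ of $u/V$ as $x\to z$ in $\Omega_{\rm out}$ is finite. Suppose that $u(x_j)\le(a-\delta)V(x_j)$ along a nontangential sequence $x_j\to z$, with $\delta>0$. Let $r_j=2|x_j-z|$, and for $\epsilon\in(0,1)$ put
\[w_j=\bigl((a+\epsilon)V-u\bigr)^+(z+r_j\,\cdot)\big/m_z(r_j).\]
The function $(a+\epsilon)V-u$ is nonnegative in a fixed neighborhood of $z$. Hence, for large $j$, we have $Lw_j\le C_\epsilon r_j^{2s-\beta}$ in the part of the rescaled $\Omega_{\rm out}$ that lies in $Q_{R_0}$. By (F4), applied to the rescalings of $u$ and $V$, we have $w_j\ge c$ in the ball of radius $c$ centered at $(x_j-z)/r_j$. Here $c$ is independent of $j$ and $\epsilon$. For $j$ large, Proposition \ref{prop-two}(c) gives $u\le(a+\epsilon-c')V$ near $z$, with $c'>0$ independent of $\epsilon$. For $\epsilon<c'$ this contradicts the definition of $a$.

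(b) By Lemma \ref{lem-chain}, $u>0$ in $\Omega$. By Proposition \ref{prop-two}(c), near each point of $E$ the function $u$ lies above a positive multiple of the monotone solution in $\Omega_{\rm in}$. For that solution, $k>0$ almost everywhere by the previous proof.
\end{proof}

\section{Final comments and remarks}\label{s7}

We close by showing that neither the cone condition nor the restriction $s>\frac14$ can be dropped.

\begin{prop}\label{ex-cone}
Let $L$ be of the form \eqref{L}--\eqref{ell}, with $\mu(\mathcal C_M)=0$, and let $\Omega=\mathcal C_M$. There are bounded functions $u,v\ge0$, continuous in $Q_1$ and vanishing in $Q_1\setminus\Omega$, which are positive and $L$-harmonic in $\Omega\cap Q_1$, and such that $v/u\to0$ at the origin.
\end{prop}

\begin{prop}\label{ex-quarter}
Let $0<s\le\frac14$, and let $L$ be the operator \eqref{cyl}. There are a bounded $C^1$ domain $\Omega$ and a set $E\subset\partial\Omega$ with $\mathcal H^{n-1}(E)>0$ such that, for every $f\in L^\infty(\Omega)$, the solution of \eqref{dir} satisfies $u/d^s\to0$ nontangentially on $E$.
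\end{prop}

Thus $\frac14$ is the exact threshold for the class \eqref{L}--\eqref{ell}. The second example uses an atom of $\mu$ tangent to the boundary. We do not determine which individual spectral measures satisfy Hopf's lemma almost everywhere when $s\le\frac14$.

\begin{proof}[Proof of Proposition \ref{ex-cone}]
Let $P(x)=x_n^2-M^2|x'|^2$ and $W=P^s1_{\Omega\cap Q_3}$. For $x\in\Omega$ and $\theta\in\operatorname{supp}\mu$, the polynomial $r\mapsto P(x+r\theta)$ is concave, and it is positive exactly when $x+r\theta\in\Omega$. By (F3),
\[-C\le LW\le0\quad\text{in }\Omega\cap Q_2 .\]
Concavity also gives $W(x+r\theta)\le C|x|^s$ for such $x$ and $\theta$.

Write $T_r=T_{\Omega\cap Q_r}$. By Lemma \ref{lem-comp}(b) and scaling, $W\le CT_r$ in $Q_{r/2}$ for all $r\le1$. Let $v$ solve \eqref{dir} in $\Omega\cap Q_2$, where $f\le0$ is a nonzero smooth function with compact support in $(\Omega\cap Q_2)\setminus\overline{Q_1}$. Then $0<v\le CW$ in $\Omega\cap Q_2$. Let $u$ be $L$-harmonic in $\Omega\cap Q_1$ and equal to $1_{\R^n\setminus Q_2}$ elsewhere. Then $u\ge cT_1$. So it suffices to show that the finite number $a=\limsup_{x\to0}v/T_1$ is zero.

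Suppose that $a>0$. Given $\epsilon>0$, the function $w=(a+\epsilon)T_1-v$ is nonnegative near the origin, and $w^-\le CW$. Hence, for small $r$,
\[Lw^+\le-a+C_\epsilon|x|^s\le-a/2\qquad\text{in }\Omega\cap Q_r .\]
It follows that $w\ge\frac a2T_r\ge cav$ in $Q_{r/2}$, with $c$ independent of $\epsilon$. Thus $a\le(a+\epsilon)/(1+ca)$, which is false for small $\epsilon$.
\end{proof}

The next construction uses widely separated scales, like the singular elliptic measures of \cite{CFK}.

\begin{proof}[Proof of Proposition \ref{ex-quarter}]
It suffices to find a periodic $C^1$ graph in $\R^2$ for which $k=0$ on a set of positive measure. Indeed, we may add dummy variables and take a bounded $C^1$ domain that coincides with the epigraph in a large box. Then $|u|\le CV$ in a smaller box, and Proposition \ref{prop-rell} concludes. All the graphs below are $1$-periodic and $1$-Lipschitz, and \eqref{cone} holds because $e_2$ is an atom of $\mu$.

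\smallskip
\emph{Step 1: a single scale.} Let $\epsilon\ll\vartheta\le\frac12$. Take a smooth periodic function $p$ with $0\le p\le\epsilon$ and $|p'|\le2\vartheta$, such that
\[p=0\ \text{ on }[-\tfrac14,\tfrac14],\qquad p=\epsilon\ \text{ on }[\tfrac14+\tfrac\epsilon\vartheta,\tfrac34-\tfrac\epsilon\vartheta].\]
Let $E_p\subset\T$ be the union of these two intervals. Then $|E_p|=1-\sigma$, where $\sigma=2\epsilon/\vartheta$. Let $V_p$ and $k_p$ correspond to the graph of $p$.

The function $w=(x_2)_+^s-V_p$ is nonnegative. It is $L$-harmonic above the graph and equals $(x_2)_+^s$ below it. Let $x_1=\frac14-X$, with $R_0\epsilon/\vartheta\le X\le\frac18$. Every horizontal line through $B_{\epsilon/4}((x_1,\epsilon/2))$ crosses the rectangle $[\frac14+X,\frac14+2X]\times[\frac\epsilon4,\frac{3\epsilon}4]$, where $w\ge c\epsilon^s$. By Lemma \ref{lem-comp}(a), $w\ge c\epsilon^{3s}X^{-2s}$ in the concentric ball of half the radius. Proposition \ref{prop-two}(c), for the half-plane at scale $\epsilon$, now gives
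\[1-k_p(x_1)\ge c(\epsilon/X)^{2s}.\]
On the other hand, $\int_{E_p}k_p^2\le1$ by \eqref{rell}. Since $2k=1+k^2-(1-k)^2$, we conclude that
\begin{equation}\label{gain}
\int_{E_p}k_p\le1-2\omega,\qquad\omega=c\,\epsilon\int_{R_0/\vartheta}^{1/(8\epsilon)}Y^{-4s}dY .
\end{equation}

As $s\le\frac14$, we have $\omega/\sigma\to\infty$ when $\epsilon\to0$ with $\vartheta$ fixed. For each $i\ge4$ choose a profile with $\vartheta=2^{-i}$, $\sigma\le2^{-i}$ and $\omega\ge2^i\sigma$, and repeat it $\lceil2^{-i}/\sigma\rceil$ times. We obtain a sequence of profiles $(p_j)_{j\ge0}$ with
\[\vartheta_j\to0,\qquad\sum_j\sigma_j\le\tfrac14,\qquad\sum_j\omega_j=\infty .\]

\smallskip
\emph{Step 2: iteration.} We construct smooth functions $g_j$ and decreasing finite unions $E_j$ of closed intervals, with $g_j'=0$ on $E_j$. We start from $g_0=0$ and $E_0=\T$, and denote by $V_j,q_j,k_j$ the objects associated with $g_j$.

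Let $1/\delta_j$ be a large integer. Put $g_{j+1}=g_j+\delta_jp_j(\cdot/\delta_j)$ on each interval $[i\delta_j,(i+1)\delta_j]$ contained in $E_j$, and $g_{j+1}=g_j$ elsewhere. Fix, before choosing $\delta_j$, a finite union $E_j'$ of closed intervals in the interior of $E_j$, with $|E_j\setminus E_j'|\le\sigma_j$. Set
\[E_{j+1}=\{x_1\in E_j':\ x_1/\delta_j\in E_{p_j}\}.\]
We claim that, as $\delta_j\to0$,
\begin{equation}\label{homog}
k_{j+1}(x_1)-k_j(x_1)\,k_{p_j}(x_1/\delta_j)\longrightarrow0\qquad\text{uniformly on }E_j' .
\end{equation}
Indeed, $V_j(\cdot-\delta_je_2)\le V_{j+1}\le V_j$ by Lemma \ref{lem-V}. Since $g_j$ is smooth, $q_j$ is bounded and continuous up to $t=0$, as in the first step of the proof of Proposition \ref{prop-log} (which does not use $s>\frac14$). Consider points $z=(i\delta_j,g_j(i\delta_j))$ with $i\delta_j\to\bar x_1\in E_j'$. The functions $\delta_j^{-s}V_{j+1}(z+\delta_j\,\cdot)$ are bounded by $C_j(1+|x|)^s$. Any limit is $L$-harmonic above the graph of $p_j$ and vanishes below it. It lies between $k_j(\bar x_1)(x_2-1)_+^s$ and $k_j(\bar x_1)(x_2)_+^s$, so it equals $k_j(\bar x_1)V_{p_j}$ by uniqueness. The difference between the rescaled function and this limit is therefore $o(1)(1+|x|)^\beta$. Proposition \ref{prop-two}(b), applied to this difference, gives \eqref{homog}.

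By \eqref{gain} and \eqref{homog}, for $\delta_j$ small enough,
\[\int_{E_{j+1}}k_{j+1}\le(1-\omega_j)\int_{E_j}k_j,\qquad|E_{j+1}|\ge|E_j|-2\sigma_j .\]
Once $g_j$ is defined, we also choose $h_j\le2^{-j}$ with $\int_{E_j}q_j(\cdot,2h_j)\le2\int_{E_j}k_j$, and we require that $\sum_{i\ge j}\delta_i\le h_j$.

\smallskip
\emph{Step 3: the limit.} The functions $g_{j+1}'-g_j'$ are nonzero on pairwise disjoint sets and are bounded by $2\vartheta_j\to0$. Hence $g_j$ converges in $C^1$ to a function $g$, and $g_j\le g\le g_j+h_j$. The set $E=\bigcap E_j$ has measure at least $\frac12$. Since $V\le V_j$, monotonicity gives $q(\cdot,h_j)\le2^sq_j(\cdot,2h_j)$. Therefore
\[\int_Eq(\cdot,h_j)\le2^{1+s}\prod_{i<j}(1-\omega_i)\longrightarrow0 .\]
By Fatou's lemma, $k=0$ almost everywhere on $E$.
\end{proof}

\end{document}
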